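# Sharp Spielman–Teng theorems for random combinatorial matrices of every density

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $Q$ be an $n\times n$ random matrix whose rows are independent and uniform among the $\{0,1\}$-vectors with exactly $d=pn$ ones. We determine the lower tail of its least singular value up to a factor $1+o(1)$, from the invertibility threshold $d=\log n+O(1)$ up to $d=n/2$. Conditionally on $Q$ being invertible, the probability that $s_n(Q)\le\varepsilon\sqrt{p(1-p)/n}$ is $(1+o(1))(1-e^{-\varepsilon-\varepsilon^2/2})$. This holds uniformly for $\varepsilon\ge e^{-Kd}+\binom nd^{-1+\delta}$, where $K,\delta>0$ are arbitrary constants. For sparse matrices, this range extends far below the probability of singularity.

## 1. Introduction

The least singular value of an $n\times n$ real matrix $M$ is
$$s_n(M)=\min_{\|x\|=1}\|Mx\|.$$
For matrices with independent standard Gaussian entries, Edelman [4] showed that for fixed $\varepsilon>0$,
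$$\Pr\big(s_n(M)\le\varepsilon n^{-1/2}\big)\longrightarrow1-e^{-\varepsilon-\varepsilon^2/2}.\tag{1}$$
Spielman and Teng [19] conjectured that for random sign matrices the left side is at most $\varepsilon+c^n$ for all $\varepsilon\geq 0$, with some $c<1$. Rudelson and Vershynin [17] proved this up to a constant factor, and Tikhomirov [21] obtained such a bound with $c=1/2+o(1)$. Tao and Vu [20] proved that (1) is universal, and Sah, Sahasrabudhe and Sawhney [18] obtained the bound $(1+o(1))\varepsilon+c^n$. Recent preprints prove the conjecture itself [5, 7] and determine the asymptotic singularity probability [9]. For sparse matrices with independent entries, see [2, 10, 15].

**Random combinatorial matrices:** Let $Q=Q_{n,d}$ have independent rows, each uniform among the vectors in $\{0,1\}^n$ with exactly $d$ ones. Nguyen [16] initiated the study of its singularity for $d=n/2$. In that case, Jain [11] proved
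$$\Pr(s_n(Q)\le\eta)\lesssim\eta n^2\qquad\text{for }\eta\ge2^{-n^{0.0001}}.$$
Tran [22] improved this to $C\eta\sqrt n+2e^{-cn}$, and Jain, Sah and Sawhney [12] to $C_\delta\eta\sqrt n+(1/2+\delta)^n$.

Much less is available when $d=o(n)$. Ferber, Kwan and Sauermann [13] showed that $Q$ is invertible with high probability for $(1+\delta)\log n\le d\le n/2$. Li, Litvak and Yu [14] proved that $\Pr(s_n(Q)\le n^{-b})\lesssim d^{-1/2}$ for $C\log n\le d\le n/2$, with an exponent $2<b\lesssim\log\log n$.

### 1.1 Our results

Throughout, we write
$$p=d/n,\qquad q=1-p,\qquad\sigma=\sqrt{pq},\qquad\lambda=nq^n.$$
Thus $\lambda$ is the expected number of zero columns.

**Theorem 1.1.** *Fix $K,\delta>0$. Uniformly over $\log n-K\le d\le n/2$ and $\varepsilon\ge e^{-Kd}+\binom nd^{-1+\delta}$,*
$$\Pr\Big(s_n(Q)\le\frac{\varepsilon\sigma}{\sqrt n}\ \Big|\ Q\text{ is invertible}\Big)=(1+o(1))\big(1-e^{-\varepsilon-\varepsilon^2/2}\big).$$

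Including the singular matrices gives one formula for the whole distribution function.

**Theorem 1.2.** *Fix $\delta>0$. Uniformly over $1\le d\le n/2$ and $\varepsilon\ge0$,*
$$\Pr\Big(s_n(Q)\le\frac{\varepsilon\sigma}{\sqrt n}\Big)=(1+o(1))\big(1-e^{-\lambda-\varepsilon-\varepsilon^2/2}\big)+O\big((1/2+\delta)^n\big).$$
*In particular, the additive error can be omitted when $d\le(1/2-\delta)n$.*

**Remark 1.3.** In the setting $d=n/2$ of [11, 12, 22], we obtain
$$\Pr(s_n(Q)\le\eta)=(2+o(1))\eta\sqrt n\qquad\text{for }(1/2+\delta)^n\le\eta\ll n^{-1/2}.$$
The base $1/2$ is optimal, because two rows may coincide. For $d=o(n)$ the singularity probability is $e^{-O(d)}$, while Theorem 1.1 reaches $\varepsilon=e^{-Kd}$ for every $K$.

**Remark 1.4.** Both theorems extend to $d>n/2$, with $d$ replaced by $n-d$. Indeed, let $J$ be the all-ones matrix and $d\le n/2$. Then $J-Q=Q(J/d-I)$, and $J/d-I$ acts as $-1$ on $\mathbf 1^\perp$ and as $q/p\ge1$ on $\mathbf 1$. By (3) below, $s_n(Q)\le s_n(J-Q)\le(1+O(1/d))s_n(Q)$ whenever (2) holds.

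### 1.2 Discussion and future work

We give no rate for the $o(1)$ terms, so we do not obtain an inequality with coefficient exactly $1$. Theorem 1.2 does not give the leading term when both $d=(1/2-o(1))n$ and $\varepsilon\le(1/2+o(1))^n$. We also expect that the term $e^{-Kd}$ in Theorem 1.1 can be removed.

**Organization:** Section 2 outlines the argument and Section 3 collects tools. Sections 4 and 5 prove Theorems 1.1 and 1.2.

**Notation:** We write $\xi$ for a random row and identify it with its support. The matrix $A_r$ consists of the first $n-r$ rows of $Q$, and $A^+$ is the pseudoinverse of $A$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm. A vector is $k$-sparse if it has at most $k$ nonzero coordinates. We take $n$ large and ignore immaterial rounding.

## 2. Outline of the proof of Theorem 1.1

### 2.1 Earlier approaches

Sah, Sahasrabudhe and Sawhney [18] relate very small values of $\varepsilon$ to much larger ones, at which the universality theorem of Tao and Vu [20] applies. We follow this plan, and we use the sampling argument of [20] to prove the required limit law for $Q$.

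Anti-concentration at very small scales comes from Tikhomirov's inversion of randomness [21]. We implement it through high moments of a Fourier integral, an idea used by Hu, Song and Wu [9] for independent entries. Our treatment of almost-constant vectors, by nets and by rows that meet a set of columns only once, is in the spirit of [2, 14, 15].

### 2.2 Our approach

Suppose that $A_1$ has full rank, that $v$ is a unit vector in its kernel, and that $\xi$ is the last row. If $\|Q^{-1}\|$ is unusually large, it is essentially $\|(A_1^+)^T\xi\|/|\langle v,\xi\rangle|$. We show that the joint law of the numerator and the denominator looks the same at all small scales of the denominator (Proposition 4.9).

Sparsity causes a further difficulty. Nets and expansion show that $v$ is spread out only up to a factor $n^{O(1/\log d)}$, and we can afford no loss. We remove this factor in two steps. A recursion which deletes one column, together with the rows meeting it, shows that the coordinates of unit kernel vectors are $O(\sqrt p)$ in a strong averaged sense (Lemma 4.11). Exposing the last $d$ rows one at a time then gains a power of $d$ (Proposition 4.13). This is enough for a central limit theorem.

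## 3. Tools and auxiliary results

In Sections 3 and 4 we fix $K\ge10$ and $0<\delta\le1/2$, assume that $\log n-K\le d\le n/2$, and put
$$\beta=e^{-Kd}+\binom nd^{-1+\delta}\ge2^{-n}.$$
Constants $c,C$ may depend on $K$ and $\delta$. A probability is *negligible* if it is $O(n\beta)$.

### 3.1 The operator norm

**Lemma 3.1.** *If $A$ has at most $n$ independent rows distributed as $\xi$, then with probability at least $1-e^{-2Kd}$,*
$$\|A-pJ\|\le C_1\sqrt d.\tag{2}$$

*Proof.* Let $X$ have independent Bernoulli($p$) entries, and obtain $A$ by adding or removing uniformly random ones in each row. On average at most $\sqrt d$ entries per row change. By symmetry, $\mathbb E[X-pJ\mid A]=\alpha(A-pJ)$ with $\alpha=1-o(1)$.

By [1, Corollary 3.12 and Remark 3.13], $\Pr(\|X-pJ\|\ge C\sqrt d+t)\le2ne^{-ct^2}$. Jensen's inequality now gives $\mathbb E\exp(c'\|A-pJ\|^2)\le e^{Cd}$, and Markov's inequality finishes the proof. ∎

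Suppose that $A$ has at least $n/2$ rows and satisfies (2). From $Ax=p\langle x,\mathbf 1\rangle\mathbf 1+(A-pJ)x$ we get
$$\sqrt p\,|\langle x,\mathbf 1\rangle|\le C\big(\|x\|+\|Ax\|/\sqrt d\big).\tag{3}$$
Hence, for a uniformly random set $U$ of any given size at most $d$,
$$\mathbb E\langle x,\mathbf 1_U\rangle^2\le Cp\|x\|^2\quad\text{if $x$ is orthogonal to all but at most one row of }A.\tag{4}$$

### 3.2 Anti-concentration on slices

Let $V(x)$ be the average of $1-\cos(x_j-x_l)$ over pairs $j\ne l$, and let $\Sigma(z)=\sum_j\min(z_j^2,1)$. The next lemma uses the familiar pairing of coordinates; compare [11, 22].

**Lemma 3.2.** *Let $\zeta$ be uniform on a slice of $\{0,1\}^m$, and let $k$ be the smaller of its numbers of ones and zeros. Then $|\mathbb Ee^{i\langle x,\zeta\rangle}|\le e^{-kV(x)/64}$.*

*Proof.* Choose $\lfloor m/2\rfloor$ disjoint pairs on which the average of $1-\cos(x_j-x_l)$ is at least $V=V(x)$. Let $N$ count the pairs containing exactly one $1$. Given $N$, these pairs form a uniformly random subset, and their orientations are independent.

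Since $|\cos(t/2)|\le1-(1-\cos t)/4$, Maclaurin's inequality bounds the characteristic function by $\mathbb Ee^{-VN/4}$. We have $\mathbb EN\ge k/2$, and exposing the $k$ minority positions gives $\mathbb Ee^{-sN}\le e^{-sk/2+2s^2k}$ by Azuma's bound. Take $s=V/16$. ∎

**Lemma 3.3.** *The following hold with an absolute constant $c_0>0$.*

*(a) If $A$ has at least $n/2$ independent rows distributed as $\xi$, and $z$ is $n/2$-sparse, then*
$$\mathbb E\exp\big(-\operatorname{dist}(Az,\mathbb R\mathbf 1)^2\big)\le(1+p\Sigma(z))^{-4c_0n}.$$

*(b) Let $m$ be even, and let $\zeta_1,\zeta_2,\dots$ be independent, each uniform on a slice of $\{0,1\}^m$. Suppose that for $k\in T$ the vector $\zeta_k$ has at least $pm/2$ ones and at least $pm/2$ zeros. Then*
$$\mathbb E\exp\Big(-\tfrac12\Big\|\sum_kz_k\zeta_k\Big\|^2\Big)\le(1+p\Sigma(z_T))^{-c_0m}.$$

*Proof.* All constants here are absolute. Let $g$ be standard Gaussian and put $\Psi_z(t)=\sum_j(1-\cos tz_j)$. For $t\ne0$ we have $\Pr(1-\cos gt\le\eta\min(t^2,1))\le C\sqrt\eta$. By Markov's inequality, $\Pr(\Psi_z(g)<\eta\Sigma(z)/2)\le2C\sqrt\eta$. Therefore, with $a=s\Sigma(z)$,
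$$\mathbb Ee^{-s\Psi_z(g)}\le\min\big\{1-c\min(a,1),\,Ca^{-1/2}\big\}\le(1+a)^{-c'}.\tag{5}$$

For (a), let $R_i$ be the rows of $A$. The squared distance is at least $\frac12\sum_i\langle R_{2i}-R_{2i-1},z\rangle^2$, and each pair of rows contributes a factor $\mathbb E_g|\mathbb E_\xi e^{ig\langle z,\xi\rangle}|^2$. Since $V(gz)\ge\Psi_z(g)/n$, Lemma 3.2 and (5) apply.

For (b), write the left side as a Gaussian average of characteristic functions. By Lemma 3.2 it is at most
$$\mathbb E\exp\Big(-cpm\operatorname*{avg}_{j\ne l}\Psi_{z_T}(g_j-g_l)\Big),$$
where $g_1,\dots,g_m$ are independent standard Gaussians. Jensen's inequality over perfect matchings bounds this by $(\mathbb Ee^{-2cp\Psi_{z_T}(g_1-g_2)})^{m/2}$. Now use (5). ∎

**Lemma 3.4.** *Let $\kappa>0$ be a sufficiently small constant. If $|S|\le\kappa d$ and $W$ is a subspace of dimension at most $2\kappa n$, then*
$$\Pr\big(\operatorname{dist}(\xi,W)\le\sqrt{\kappa d}\ \big|\ \xi\supseteq S\big)\le\beta/d.$$

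*Proof.* The conditioned and unconditioned vectors can be coupled to differ in at most $2|S|$ coordinates. It therefore suffices to bound the unconditional probability that $\operatorname{dist}(\xi,W)\le3\sqrt{\kappa d}$.

Suppose first that $p\le p_0$, where $p_0=p_0(K)$ is small. Let $P$ be the projection onto $W$. For $|U|\le d$, the set
$$B(U)=\{j:(P\mathbf 1_U)_j\ge0.4\text{ or }P_{jj}\ge0.1\}$$
has size at most $7d+20\kappa n$. On our event, $(P\xi)_j\ge0.9$ for at least $4d/5$ indices $j\in\xi$. Fix such an index, and let $U$ be a uniformly random subset of $\xi$. Given $j\notin U$, the sets $U$ and $U'=\xi\setminus(U\cup\{j\})$ are exchangeable, and $j\in B(U)\cup B(U')$. Thus $j\in B(U)\setminus U$ with probability at least $1/4$.

Consequently, some $U\subseteq\xi$ satisfies $|(\xi\setminus U)\cap B(U)|\ge d/5$. Draw $\xi$ as an ordered sample, and take a union bound over the positions of these two disjoint sets. This gives probability at most $3^d(14p+40\kappa)^{d/5}\le e^{-Kd}/d$.

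If $p>p_0$, cover the ball of radius $\sqrt d$ in $W$ by $(3/\sqrt\kappa)^{2\kappa n}$ balls of radius $\sqrt{\kappa d}$. A ball of radius $4\sqrt{\kappa d}$ contains at most $\sum_{i\le64\kappa d}\binom ni$ Boolean vectors. For small $\kappa$, the product of these two numbers is at most $\binom nd^\delta/d$. ∎

### 3.3 Sampling without replacement

**Lemma 3.5.** *Let $\Phi\ge0$ satisfy $\Phi(0)=0$, with $\Phi(t)/t$ nondecreasing and $\Phi(t)/t^b$ nonincreasing. Let $X$ be the sum of $D$ independent samples of size $k$, each drawn without replacement from a finite list of Euclidean vectors. If $w$ is a uniform element of the list, then*
$$\mathbb E\Phi(\|X\|)\le C_b\,\Phi\Big(\|\mathbb EX\|+\sqrt{Dk\,\mathbb E\|w\|^2}\Big)+C_b\,Dk\,\mathbb E\Phi(\|w\|).$$

*Proof.* The function $\Phi$ is within a factor $b$ of the convex function $\int_0^t\Phi(s)\,ds/s$. By Hoeffding's convex comparison [8, Theorem 4], whose proof applies to vectors, we may sample with replacement.

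Burkholder's inequality [3, Theorem 21.1] states that $\mathbb E\Phi(|M|)\le C_b\mathbb E\Phi(s(M))+C_b\mathbb E\Phi(\max_i|\Delta_i|)$ for a martingale $M$ with differences $\Delta_i$ and conditional square function $s(M)$. Apply it to the Doob martingale of $\|X\|-\mathbb E\|X\|$. Here $|\Delta_i|\le\|w_i\|+\mathbb E\|w\|$, where $w_i$ is the $i$th summand. ∎

For a subspace $W$ with orthogonal projection $P$, put
$$\operatorname{loc}(W)=p\|P\mathbf 1\|^2+\sum_jP_{jj}\min(1,P_{jj}/p).$$

**Lemma 3.6.** *If $\operatorname{loc}(W)\to0$ and $z\in W$ is a unit vector, then $\langle z,\xi\rangle/\sigma$ converges in law to a standard Gaussian, and its second moment tends to $1$.*

*Proof.* Let $\bar z$ be the average coordinate of $z$. The mean is $p\langle z,\mathbf 1\rangle/\sigma=o(1)$, and the variance is $\frac n{n-1}(1-n\bar z^2)=1+o(1)$. Since $z_j^2\le P_{jj}$, for every fixed $\eta>0$ we have
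$$\sum_j(z_j-\bar z)^2\,1\{|z_j-\bar z|>\eta\sigma\}\to0.$$
Under this Lindeberg condition, the Erdős–Rényi–Hájek theorem [6] gives asymptotic normality. ∎

## 4. Proof of Theorem 1.1

Let $\mathcal I$ be the event that $Q$ is invertible, and let $\mathcal E(\varepsilon)=\{0<s_n(Q)\le\varepsilon\sigma/\sqrt n\}$. We work along an arbitrary sequence $d=d(n)$. The theorem reduces to two propositions.

**Proposition 4.1.** *We have $\Pr(\mathcal I)=e^{-\lambda}+o(1)$. For fixed $\varepsilon>0$, we have $\Pr(\mathcal E(\varepsilon)\mid\mathcal I)\to1-e^{-\varepsilon-\varepsilon^2/2}$.*

**Proposition 4.2.** *If $\varepsilon,\varepsilon'\ge n^2\beta$ both tend to zero, then $\Pr(\mathcal E(\varepsilon))/\varepsilon-\Pr(\mathcal E(\varepsilon'))/\varepsilon'\to0$.*

To deduce the theorem, it suffices to treat $\varepsilon\ge n^2\beta$, since we may replace $(K,\delta)$ by $(K+3,\delta/2)$. As $\lambda\le e^K$, the probability $\Pr(\mathcal I)$ is bounded below. Passing to a subsequence, assume that $\varepsilon$ has a limit in $[0,\infty]$. If the limit is nonzero, Proposition 4.1 and monotonicity apply. Otherwise, choose $\varepsilon'\to0$ so slowly that Proposition 4.1 gives $\Pr(\mathcal E(\varepsilon'))/\varepsilon'=\Pr(\mathcal I)+o(1)$, and use Proposition 4.2.

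### 4.1 Dealing with almost-constant vectors

In this subsection $A=A_r$ with $0\le r\le d$. Put $\|z\|_A=\operatorname{dist}(Az,\mathbb R\mathbf 1)/\sqrt d$. Under (2), this seminorm is at most $C_1\|z\|$. Fix an integer $k_*\ge3K$ with $(1+k_*)^{c_0}\ge e^{2K}$.

**Lemma 4.3.** *There is $c_1>0$ with the following property. Let $1/2\le s\le k_*/p$ and $1\le k\le n/2$ satisfy $k\log(en/k)\le c_1ds$. Outside an event of probability $(1+ps)^{-c_0n}$, if (2) holds, then for every $k$-sparse $z$ there is an $s$-sparse $z'$ with*
$$\|z-z'\|\le C\|z\|_A+e^{-c_1d}\|z\|.\tag{6}$$
*For $s\ge k_*$, the exceptional probability is at most $e^{-2Kd}$.*

*Proof.* We may assume that $z$ is not $s$-sparse, and rescale so that $\Sigma(z)=s$. Let $z'$ retain the coordinates of modulus greater than $1$. It is $s$-sparse, and $\|z-z'\|\le\sqrt s$. It remains to prove $\|z\|_A\ge c\sqrt s$ when $\|z\|\le e^{c_1d}\sqrt s$.

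Since $ps\le k_*$, we have $n\log(1+ps)\ge cds$. By Lemma 3.3(a), a fixed such $z$ satisfies $\|z\|_A\ge c'\sqrt s$ except with probability $(1+ps)^{-2c_0n}$.

Treating large and small coordinates separately, the set of these $z$ has a net of mesh $c'\sqrt s/(2C_1)$ and size at most $(Cn/k)^ke^{c_1ds}$. Here $C$ does not depend on $c_1$. For small $c_1$, this size is at most $(1+ps)^{c_0n}$, so a union bound applies. The last assertion follows from $1+pk_*\ge(1+k_*)^p$. ∎

For small $d$ we also use the bipartite graph of $A$. Call a column *low* if it has at most $d/100$ ones, and let $L$ be the set of low columns.

**Lemma 4.4.** *If $d\le\log^2n$, the following hold with probability $1-O(e^{-2Kd})$.*

*(i) We have $|L|\le\sqrt n/2$. The set $L$ splits into clusters of fewer than $k_*$ columns, and no row meets two clusters.*

*(ii) Let $T\subseteq[n]\setminus L$ with $|T|\le n/d^4$. For all but at most $|T|/d^{1/4}$ columns $j\in T$, at least $d/200$ rows meet $T\cup L$ exactly in $j$.*

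*Proof.* The number of rows meeting $t\le\sqrt n$ given columns is binomial with mean $(1-o(1))td$. By Chernoff's bound, these columns are all low with probability at most $e^{-0.9td}$, even if a bounded number of rows is fixed in advance. A union bound with $t=\sqrt n/2$ bounds $|L|$.

Join two low columns if their distance in the bipartite graph is at most four. Any $k_*$ columns connected in this way lie in a tree with at most $4k_*$ edges. The expected number of such trees with $k_*$ low columns is $O(nd^{4k_*}e^{-0.9k_*d})=O(e^{-2Kd})$. This proves (i). It also shows that each column shares a row with fewer than $k_*$ low columns.

For $|T|=k\le n/d^4$, put $X=|\xi\cap T|$. From $\Pr(X\ge j)\le(kp)^j/j!$ we get $\mathbb E(kpd)^{-(X-1)_+}\le1+k/n$. Hence, writing $R_i$ for the rows,
$$\Pr\Big(\sum_i(|R_i\cap T|-1)_+\ge kd^{2/3}\Big)\le e^k(kd^2/n)^{kd^{2/3}}\le e^k(k/n)^{kd^{2/3}/2}.$$
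The sum over all nonempty $T$ in this range is at most $n^{1-d^{2/3}/4}\le e^{-2Kd}$.

Outside this event, two columns share at most $2d^{2/3}$ rows. So a column outside $L$ has $O(d^{2/3})$ ones in rows that meet $L$. Moreover, the columns of $T$ have in total at most $2|T|d^{2/3}$ ones in rows meeting $T$ more than once. These two facts give (ii). ∎

Under (2), every column has $O(d)$ ones. For $d\le\log^2n$ and $2n/d^4$-sparse $z$, the vector $Az$ is therefore $o(n)$-sparse, and
$$\|z\|_A\ge\|Az\|/(2\sqrt d).\tag{7}$$

Call $A$ *degenerate* if $Az\in\mathbb R\mathbf 1$ for some nonzero $k_*$-sparse $z$. Since $Q\mathbf 1=d\mathbf 1$, an invertible $Q$ is nondegenerate.

Let $t_k(x)$ be the distance from $x$ to the set of vectors that are constant outside some $k$ coordinates. Fix $0<\gamma\le1/2$ with $\gamma\log(e/\gamma)\le c_1$, and write
$$\tau(x)=t_{\gamma n}(x),\qquad\Lambda(k)=C_0(n/k)^{C_0/\log d},$$
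where $C_0$ is a large constant.

**Proposition 4.5.** *With probability $1-O(e^{-Kd})$, either $A$ is degenerate, or every $x$ satisfies*
$$\|x\|\le\sqrt d\,\Lambda(1)\Delta,\qquad t_k(x)\le\Lambda(k)\Delta\quad(\sqrt n\le k\le\gamma n),\tag{8}$$
*where $\Delta=\max\{\tau(x),\|Ax\|/\sqrt d\}$. If $d\ge n^{1/100}$, then with probability $1-e^{-cd}$ every $x$ satisfies $\|x\|\le C\Delta$.*

*Proof.* Assume (2). Write $x=a\mathbf 1+z+w$, where $z$ is $\gamma n$-sparse and $\|w\|=\tau(x)$. Then $\|z\|_A\le C\Delta$.

Use Lemma 4.3 to reduce the support size of $z$ to $k_*/p$, and then repeatedly from $k$ to $\max(k_*,k/d^{1/4})$. If $d>\log^2n$, the lemma applies until we reach a $k_*$-sparse vector.

If $d\le\log^2n$, it applies until $k\le n/d^4$. From then on, let $T$ be the part of the support outside $L$, and set to zero the coordinates supplied by Lemma 4.4(ii). By (7), this step also satisfies (6). We finish with a vector supported on $L$.

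In both cases there are $I=O(\log n/\log d)=o(d)$ steps, and the successive vectors satisfy
$$\|z-z^{(i)}\|+\|z^{(i)}\|_A\le C^{i+1}\big(\Delta+e^{-c_1d}\|z\|\big).$$

If $A$ is nondegenerate, then the differences of its rows, restricted to any $k_*$ coordinates, span $\mathbb R^{k_*}$. They have entries in $\{0,\pm1\}$, so $\|y\|\le C\sqrt d\|y\|_A$ for all $k_*$-sparse $y$. For $d\le\log^2n$, Lemma 4.4(i) and (7) extend this to all $y$ supported on $L$.

Apply this bound to $z^{(I)}$ and absorb the term containing $e^{-c_1d}$. We obtain $\|z\|\le\sqrt d\,C^{I+2}\Delta$, and hence $e^{-c_1d}\|z\|\le\Delta$. The first inequality in (8) follows, since (3) controls the constant component of $x$. The second holds because $z^{(i)}$ is $k$-sparse after $O(1+\log(n/k)/\log d)$ steps.

If $d\ge n^{1/100}$, then $I=O(1)$, and we may instead finish with one more use of Lemma 4.3, with $s=1/2$. ∎

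Call $x$ *gradual* if it satisfies (8) with $\Delta=\tau(x)$. A gradual vector satisfies
$$\|x\|\le n\tau(x),\qquad t_{n/\log n}(x)\le C\tau(x).\tag{9}$$

**Lemma 4.6.** *(a) The probability that $A_r$ is degenerate but has no zero column is $O(nd^2e^{-1.8d})$ if $d\le\log^2n$. It is $O(n^{k_*}(p^2+q^2)^{n-r})$ otherwise. Both bounds are $o(1)$.*

*(b) With probability $1-O(e^{-Kd})$, either $Q$ is degenerate, or only $o(n^2)$ pairs of rows leave a degenerate matrix when deleted.*

*Proof.* First let $d\le\log^2n$, and assume (2) and the conclusions of Lemma 4.4. Suppose that $z$ is $k_*$-sparse and $Az$ is constant outside two rows. Since $Az$ is $o(n)$-sparse, the constant is zero. By Lemma 4.4(ii), $z$ is supported on $L$.

In (a), this forces two low columns to share a row. By the tree count above, this has probability $O(nd^2e^{-1.8d})$. In (b), it forces the deleted pair to include one of the at most $d\sqrt n$ rows meeting $L$.

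Now let $d>\log^2n$. If $z$ has between $2$ and $k_*$ nonzero coordinates, comparison with independent Bernoulli variables gives
$$\Pr(\langle z,\xi\rangle=a)\le(1+O(1/n))(p^2+q^2).$$
For a given support there are only $O(1)$ distinct events of this form. A given column consists of ones with probability $p^{n-r}\le(p^2+q^2)^{n-r}$. This proves (a).

For (b), suppose that $Q$ is nondegenerate and has $k_*+1$ disjoint pairs of the stated kind. The corresponding sparse vectors are linearly independent, since their images are independent modulo $\mathbf 1$. Take an extreme point $z$ of the intersection of their span with $[-1,1]^n$. It has at least $k_*+1$ coordinates of modulus $1$, it is $k_*(k_*+1)$-sparse, and $\|z\|_Q=O(d^{-1/2})$. This contradicts (6) with $s=k_*$. Thus all such pairs meet one set of $2k_*$ rows. ∎

### 4.2 Dealing with gradual vectors

Fix $\kappa\le\gamma/2$ as in Lemma 3.4. A *frame* is an $n\times r$ matrix $Y$, with $1\le r\le3$, whose columns $y_i$ are gradual and satisfy
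$$\tau(y_i)=\sqrt n,\qquad\tau(Y\theta)\ge\|\theta\|_\infty\sqrt n\quad(\theta\in\mathbb R^r).$$
Every $r$-dimensional space of gradual vectors has a basis that is a frame. To see this, maximize the volume spanned by $r$ of its vectors with $\tau=\sqrt n$.

Let $\omega=(S,w,x)$, where $|S|\le\kappa d$, $w\in\mathbb R^r$ and $x\in\mathbb R^n$. Put $\psi_S(y)=\mathbb E[e^{i\langle y,\xi\rangle/\sqrt d}\mid\xi\supseteq S]$. For any $Y\in\mathbb R^{n\times r}$ and $u>0$, define
$$\begin{aligned}f_u(Y;\omega)&=u^{-r}\,\mathbb E\Big[\exp\Big(-\frac{\|Y^T\xi/\sqrt d-w\|^2}{2u^2}+\frac{i\langle x,\xi\rangle}{\sqrt d}\Big)\ \Big|\ \xi\supseteq S\Big]\\&=(2\pi)^{-r/2}\int_{\mathbb R^r}e^{-u^2\|\theta\|^2/2-i\langle\theta,w\rangle}\,\psi_S(Y\theta+x)\,d\theta.\end{aligned}\tag{10}$$
Set $F_u(Y)=\sup_{S,w}f_u(Y;S,w,0)$ and $u_1=d^{-1/4}$. Then $|f_u|\le F_u$ and $F_{u/2}\le8F_u$. By Gaussian convolution, $F_u$ is nonincreasing in $u$.

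**Lemma 4.7.** *If $Y$ is a frame, then*
$$|\psi_S(Y\theta+x)|\le e^{-c\|\theta\|^2}\qquad\text{for }4\|x\|/\sqrt n\le\|\theta\|\le c\sqrt d.$$
*Consequently $F_{u_1}(Y)\le C_2$. Also, $f_u(Y;\omega)-f_{u_1}(Y;\omega)\to0$ if $u_1\le u\to0$ and $\|x\|=O(\sqrt n)$.*

*Proof.* Put $y=Y\theta+x$. Then $\tau(y)\ge\|\theta\|\sqrt n/4$, and $t_{3n/\log n}(y)\le C\|\theta\|\sqrt n$ by (9). So there is a set $H\subseteq[n]\setminus S$ of size at least $(1-\gamma)n$ on which the coordinates of $y$ differ by $O(\|\theta\|)$. Moreover,
$$\sum_{j,l\in H}(y_j-y_l)^2\ge2|H|\tau(y)^2.$$
It follows that $V(y_{[n]\setminus S}/\sqrt d)\ge c\|\theta\|^2/d$, and Lemma 3.2 gives the first assertion. The others follow from (10), where the region $\|\theta\|>c\sqrt d$ contributes $o(1)$. ∎

At smaller scales, we first consider a Gaussian matrix in place of a frame.

**Lemma 4.8.** *Fix $\eta>0$. Let $G$ be a standard Gaussian $n\times r$ matrix, $r\le3$. For all deterministic $Y_0$ and $\omega$, and all $\beta^{1/r}\le u\le u_1$,*
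$$\Pr\big(|(f_u-f_{u_1})(Y_0+G;\omega)|\ge\eta\big)\le d^{-cn}.$$

*Proof.* Take an even $m\in[\kappa n/2,\kappa n]$. Let $\Xi$ have $m$ independent rows $\xi_k$, each conditioned to contain $S$. The difference of the two Gaussian factors in (10) lies between $0$ and $e^{-u^2\|\theta\|^2/2}h(\theta)$, where $h(\theta)=\min(1,u_1^2\|\theta\|^2)$. Expanding the $m$th moment and averaging over $G$ gives
$$\mathbb E|f_u-f_{u_1}|^m\le\mathbb E_\Xi\int\prod_{k=1}^mh(\theta_k)\,\exp\Big(-\frac{u^2\|\Theta\|_{HS}^2}2-\frac{\|\Xi^T\Theta\|_{HS}^2}{2d}\Big)\,d\Theta,\tag{11}$$
where $\Theta\in\mathbb R^{m\times r}$ has rows $\theta_k$.

Fix a set $H\subseteq[n]\setminus S$ of $m$ columns. Let $a_k=0$ if $pm/2\le|\xi_k\cap H|\le3pm/2$, and let $a_k=1$ otherwise. Then $\Pr(a_k=1)\le e^{-cd}$, and the $a_k$ are determined by $\Xi_{H^c}$. We claim that for every $\Theta$,
$$\prod_kh(\theta_k)\cdot\mathbb E\big[e^{-\|\Xi_H^T\Theta\|_{HS}^2/(2d)}\ \big|\ \Xi_{H^c}\big]\le d^{-cm}\prod_kd^{a_k}.$$
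This is immediate if $a_k=1$ for at least $m/3$ indices, or if $\|\theta_k\|\le d^{1/8}$ for at least $m/3$ indices. Otherwise, some column of $\Theta$ has at least $m/9$ entries of modulus at least $d^{1/8}/2$ in $T=\{k:a_k=0\}$. Let $z$ be this column divided by $\sqrt d$. Then $p\Sigma(z_T)\ge cd^{1/4}$, and Lemma 3.3(b) proves the claim.

The remaining Gaussian integral in (11) equals
$$(2\pi)^{mr/2}\det\big(u^2I+\Xi_{H^c}\Xi_{H^c}^T/d\big)^{-r/2}\le C^m\prod_k(u^2+D_k^2/d)^{-r/2},$$
where $D_k$ is the distance from $\xi_k$ to $\mathbb R^H+\operatorname{span}(\xi_1,\dots,\xi_{k-1})$. Given the earlier rows, Lemma 3.4 bounds the expectation of $d^{a_k}(u^2+D_k^2/d)^{-r/2}$ by
$$\kappa^{-3/2}(1+de^{-cd})+u^{-r}\beta\le C.$$
So (11) is at most $(Cd^{-c})^m$, and Markov's inequality applies. ∎

We now transfer this estimate to frames in the kernel.

**Proposition 4.9.** *There is a sequence $T_n\to\infty$ such that, with probability at least $1-e^{-n}$, the matrix $A=A_3$ has the following property. For every frame $Y\in\mathbb R^{n\times r}$ with $AY=0$, every $u\in[\beta^{1/r},u_1]$, and every $\omega$ with $\|x\|\le T_n\sqrt n$,*
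$$|f_u(Y;\omega)-f_{u_1}(Y;\omega)|\le1/T_n.\tag{12}$$

We call a matrix with this property *smooth*. Adding rows preserves smoothness. Frames in the kernel of a smooth matrix satisfy $F_u\le C_2+1$ for all $u\ge\beta^{1/r}$.

*Proof.* It suffices to treat a fixed $T\ge1$ in place of $T_n$, and constants in this proof may depend on $T$. Put $B=8(C_2+1)$. It also suffices to prove (12) under the additional assumption $F_u(Y)\le B$. Indeed, (12) gives $F_u\le C_2+1$, which yields that assumption on $[u/2,u]$. We can therefore descend from $u_1$ by induction.

*Discretization.* Suppose that $Y,u,\omega$ violate (12) and that $F_u(Y)\le B$. Then $\|w\|\le n^2$, since otherwise both terms are $o(1)$. The function $f_u$ is $O(4^n)$-Lipschitz in $(u,w)$. We may thus move $u$ upwards, and move $w$, to grids of mesh $8^{-n}$.

Let $\alpha>0$ be a small constant. Round the coordinates of $x$ independently and without bias to get $x'\in\alpha\mathbb Z^n$. For every $\xi$ we have $\mathbb E|\langle x-x',\xi\rangle|\le\alpha\sqrt d$, so each term in (12) changes by at most $\alpha B$ on average. Hence we may assume that $(u,\omega)$ belongs to a fixed set of size $C^n$, and that the difference in (12) is at least $1/(2T)$.

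*A set of small volume.* Fix $r$ and a grid value $u$. Let $\mathcal B$ be the set of $X\in\mathbb R^{n\times r}$ such that:

- $X$ is within Hilbert–Schmidt distance $2\sqrt n$ of a frame;
- $f_u(X;\emptyset,0,0)\le B+1$;
- $|(f_u-f_{u_1})(X;\omega)|\ge1/(4T)$ for some grid value $\omega$.

By (9), the matrices satisfying the first condition are covered by $8^nn^{O(n/\log n)}\le C^n$ balls of radius $C\sqrt n$. On each ball, the standard Gaussian density with the same center is at least $C^{-n}$. Lemma 4.8 therefore gives $\operatorname{vol}(\mathcal B)\le C^nd^{-cn}$. Put
$$Z=\int_{\mathcal B}e^{-\|AX\|_{HS}^2/(2du^2)}\,dX.$$
By independence of the rows and the second condition, $\mathbb EZ\le C^nd^{-cn}u^{r(n-3)}$.

*A violation makes $Z$ large.* Put $X=Y+\alpha uG$. For each $\xi$, the vector $g=G^T\xi/\sqrt d$ is standard Gaussian, and
$$\mathbb E\big|e^{-\|v+\alpha g\|^2/2}-e^{-\|v\|^2/2}\big|\le C\alpha e^{-\|v\|^2/8}\qquad(v\in\mathbb R^r)$$
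with an absolute constant $C$. Thus replacing $Y$ by $X$ changes any given value of $f_u$ or $f_{u_1}$ by $O(\alpha B)$ on average. Also, $AY=0$ gives $\mathbb E\|AX\|_{HS}^2\le3\alpha^2u^2dn$.

For small $\alpha$, with probability at least $1/2$ we have both $X\in\mathcal B$ and $\|AX\|_{HS}^2\le u^2dn$. The density of $X$ is at most $(\alpha u)^{-rn}$, so $Z\ge c^nu^{rn}$.

Since $u^{-3r}\le8^n$, Markov's inequality bounds the probability of this by $C^nd^{-cn}$. As $d\to\infty$, the sum over $r$ and $u$ is at most $e^{-n}$. ∎

Call a matrix *regular* if it satisfies (2), has linearly independent rows, and has only gradual vectors in its kernel. A regular matrix has no zero column.

**Corollary 4.10.** *The probability that $Q$ is singular and nondegenerate is negligible, and $\Pr(\mathcal I)=e^{-\lambda}+o(1)$. For any $r=r(n)\le d$, the events $\mathcal I$ and $\{A_r\text{ is regular}\}$ differ by an event of probability $o(1)$.*

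*Proof.* If $Q$ is singular, deleting some row leaves its kernel unchanged. By Proposition 4.5, we may assume that this kernel consists of gradual vectors. Choose a one-column frame $y$ in it, depending only on the other rows. If those rows form a smooth matrix, the deleted row is orthogonal to $y$ with probability at most $\beta F_\beta(y)\le C\beta$. Summing over the rows proves the first assertion.

Any $j$ given columns vanish with probability $\big(\binom{n-j}d/\binom nd\big)^n\le q^{jn}$. This is asymptotically an equality for fixed $j$ and $d=o(n)$. Bonferroni's inequalities give
$$\Pr(Q\text{ has a zero column})=(1+o(1))(1-e^{-\lambda}).\tag{13}$$
The probability that $A_r$ has a zero column and $Q$ does not is at most $n(q^{n-d}-q^n)=o(1)$. The remaining assertions follow from Lemma 4.6(a) and Proposition 4.5. ∎

### 4.3 Delocalization of the kernel

**Lemma 4.11.** *Let $r\le d\le n/\log^2n$. Fix $b\ge3$, and put $\Phi(t)=\min(t^b,d^2t^3)$. If $P$ is the projection onto $\ker A_r$, then for every $j$,*
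$$\mathbb E\Big[\Phi\Big(\sqrt{P_{jj}/p}\Big);\ A_r\text{ is regular}\Big]\le C_b.$$

*Proof.* Let $0\le i\le I=\lceil b\log n\rceil$ and $k_i=(1+10i)d=o(n)$. Consider an $m\times(n-i)$ matrix $A$ whose rows are independent uniform $d$-subsets, where $n-k_i\le m\le n-i$. Let $P$ project onto the space of kernel vectors that vanish on the zero columns of $A$. Define
$$a_i=\max_m\mathbb E\Big[\Phi\Big(\sqrt{P_{jj}/p}\Big);\ \dim\ker A\le k_i\Big].$$
We will show, with constants depending on $b$, that
$$a_i\le(C/d)\,a_{i+1}+C(i+1)^{b/2}.\tag{14}$$
Since $a_I\le n^{b/2}$, this gives $a_0\le C$, which proves the lemma.

Let $D$ be the number of rows containing $j$. Delete these rows and column $j$ to obtain $A'$, with corresponding projection $P'$. If $D=0$, then $P_{jj}=0$. Given a value $1\le D\le10d$, the matrix $A'$ belongs to the model at level $i+1$. Moreover, $\dim\ker A\le k_i$ implies $\dim\ker A'\le k_{i+1}$. We retain only this last condition.

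Call a deleted row *usable* if it avoids the zero columns of $A'$, and let $D'$ be the number of usable rows. We first discard some events, using the bound $\Phi(\sqrt{P_{jj}/p})\le\sqrt d\,n^{3/2}$.

- The events that $D>10d$, or that $A'$ fails its version of (2), have probability $O(n^{-10})$.
- If $d\ge10\log n$, then $A'$ has a zero column with probability $O(n^{-8})$. Otherwise $D'=D$.
- If $d<10\log n$, then $A'$ has at most $k_{i+1}=n^{o(1)}$ zero columns. Each deleted row is independently unusable with probability at most $n^{-1+o(1)}$. Since $\Pr(D=1)\le n^{-1+o(1)}$, the event $D'=0<D$ has probability at most $n^{-2+o(1)}$.

The discarded events contribute $O(1)$ to $a_i$.

Now condition on $A'$, $D$ and $D'\ge1$. With $j$ removed, the usable rows are independent uniform $(d-1)$-subsets of the nonzero columns of $A'$. Let $\bar R$ be their average. If $Ax=0$, the restriction $x'$ of $x$ to those columns lies in the range of $P'$, and $x_j=-\langle\bar R,x'\rangle$. Therefore
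$$\sqrt{P_{jj}}\le\|P'\bar R\|.$$

Apply Lemma 3.5 to the vectors $P'e_l/(D'\sqrt p)$, where $l$ runs over the nonzero columns of $A'$. By (3), $\|P'\mathbf 1\|\le C/\sqrt p$, so the mean of the sum has norm $O(1)$. Since $\operatorname{tr}P'\le k_{i+1}$, the sum of the second moments is $O((i+1)d/D')$. Finally, $\Phi(t/D')\le\Phi(t)/D'^3$. The conditional expectation is thus at most
$$C\Big(1+\frac{(i+1)d}{D'}\Big)^{b/2}+\frac{Cd}{D'^2}\cdot\frac1n\sum_l\Phi\Big(\sqrt{P'_{ll}/p}\Big).$$
A binomial variable $X$ satisfies $\mathbb E[X^{-s};X\ge1]\le C_s(\mathbb EX)^{-s}$. Given $D$ and $A'$, the variable $D'$ is binomial with mean at least $D/2$. The variable $D$ is binomial with mean $(1+o(1))d$. Averaging over $D'$, then $A'$, then $D$ proves (14). ∎

For regular $A$, let $\ell(A)\ge1$ be the maximum of $\|x\|/\tau(x)$ over nonzero $x\in\ker A$.

**Corollary 4.12.** *For $1\le r\le d$, we have $\mathbb E[\ell(A_r)^6;\ A_r\text{ is regular}]\le C$.*

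*Proof.* If $d\ge n^{1/100}$, use $\ell\le n$ and the last assertion of Proposition 4.5. Otherwise put $U=1+\frac1n\sum_j(P_{jj}/p)^{3/2}$. By Lemma 4.11 with $b=3$, it suffices to prove $\ell^6\le CU$.

Let $k=n/(64d^3U^2)$. By Hölder's inequality, any $k$ diagonal entries of $P$ sum to at most $1/4$. Together with (3), this gives $t_k(x)\ge\|x\|/2$ on the kernel. If $k\ge\sqrt n$, then $\ell\le2\Lambda(k)\le CU^{1/6}$. If $k<\sqrt n$, then $U\ge n^{1/5}$, whereas $\ell\le\sqrt d\,\Lambda(1)\le n^{1/200+o(1)}$. ∎

**Proposition 4.13.** *For every fixed $k$, we have $1_{\mathcal I}\operatorname{loc}(\ker A_k)\to0$ in probability.*

*Proof.* Let $P^{(s)}$ be the projection onto $\ker A_s$. By Corollaries 4.10 and 4.12, we may restrict to the event that $A_d$ is regular and $\ell(A_d)\le T$, for a fixed $T$. Condition on such an $A_d$. Constants in this proof may depend on $T$.

Fix a vector $e$, and suppose that $A_s$ has independent rows, where $s\le d$. Adding a row $\xi$ outside their span multiplies $\|P^{(s)}e\|^2$ by
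$$1-\frac{\langle z,\xi\rangle^2}{\|P^{(s)}\xi\|^2},\qquad z=\frac{P^{(s)}e}{\|P^{(s)}e\|}.$$
Define this factor to be zero if $\xi$ lies in the span, which cannot happen on $\mathcal I$, or if $P^{(s)}e=0$.

Lemma 4.7, with $\theta=1$ and the frame $\sqrt n\,z/\tau(z)$, gives $\Pr(|\langle z,\xi\rangle|\ge c\sqrt p)\ge c$. By (4), $\mathbb E\|P^{(s)}\xi\|^2\le Cps$. So the factor is at most $1-c/s$ with probability bounded below.

For $M\le s$, the $M$th moment of the factor is therefore at most $e^{-4\alpha M/s}$, where $\alpha>0$ does not depend on $M$. Take a large fixed $M\ge k$, multiply over $M<s\le d$, and use Markov's inequality. We obtain
$$\Pr\big(\mathcal I,\ \|P^{(k)}e\|^2>d^{-2\alpha}\|P^{(d)}e\|^2\ \big|\ A_d\big)\le d^{-2}.\tag{15}$$

For $e=\mathbf 1$, this and (3) give $p\|P^{(k)}\mathbf 1\|^2\to0$ in probability on $\mathcal I$. Let $H$ be the set of $j$ for which the event in (15) occurs with $e=e_j$. On $\mathcal I$,
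$$\sum_jP^{(k)}_{jj}\min(1,P^{(k)}_{jj}/p)\le kd^{-\alpha}+\sum_{j\in H}P^{(d)}_{jj}+\sum_jP^{(d)}_{jj}\,1\{P^{(d)}_{jj}>pd^\alpha\}.$$
The middle term has expectation at most $1/d$. The last term vanishes if $d>n/\log^2n$. Otherwise, Lemma 4.11 bounds its expectation over regular $A_d$ by $C_bd\,(d^{-\alpha(b-2)/2}+d^{-2})$. This tends to zero for large fixed $b$. ∎

### 4.4 Adding the last rows

Let $A$ be regular and smooth with $n-r$ rows, where $1\le r\le3$. Write $\ell=\ell(A)$, and let $P$ project onto $\ker A$. For a new row $\xi$, put
$$\rho=\frac{\|P\xi\|}\sigma,\qquad N=\sqrt{\frac{1+\|(A^+)^T\xi\|^2}n},\qquad h(A)=\frac{\sigma\|A^+\|_{HS}}{\sqrt n}.$$
A frame $Y$ spanning $\ker A$ satisfies $\|Y^T\xi\|/\sqrt d\le\sqrt3\,\ell\rho$. Smoothness therefore gives, for $|S|\le\kappa d$ and $t\ge0$,
$$\Pr(\rho\le t\mid\xi\supseteq S)\le C\max\{(\ell t)^r,\beta\}.\tag{16}$$
Call $\xi$ *tame* for $A$ if $(\ell\rho)^r\ge\beta$. It fails to be tame with probability $O(\beta)$. If we add tameness to the event in (16), the term $\beta$ can be dropped.

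To decouple $N$ from $\rho$, split $\xi$ uniformly at random into $k_0=\lceil2/\kappa\rceil$ sets $S_i$ of prescribed sizes at most $\kappa d$. Define $N_i$ like $N$, with $\mathbf 1_{S_i}$ in place of $\xi$. Then (16) applies conditionally on $S_i$. By the triangle inequality, and by (4) applied to the columns of $A^+$,
$$N\le\sum_iN_i,\qquad\mathbb E[N_i^2\mid A]\le C(1+h(A)^2).\tag{17}$$

Finally, let $x_j$ be the columns of $\sigma A^+$. If $\rho>0$, appending $\xi$ replaces them by
$$x_j-\langle x_j,\xi\rangle\frac{P\xi}{\|P\xi\|^2},\qquad\text{and adds the column}\quad\frac{\sigma P\xi}{\|P\xi\|^2}.\tag{18}$$
As $x_j\perp\ker A$, this increases $h^2$ by exactly $N^2/\rho^2$.

**Lemma 4.14.** *There is an event $\mathcal A$, determined by $A_1$, on which $A_1$ and $A_2$ are regular and smooth, and which has the following properties. The probability that $\mathcal I$ holds, $A_2$ is nondegenerate and $\mathcal A$ fails is negligible. Moreover, for every $j$,*
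$$\mathbb E\big[\|\sigma A_2^+e_j\|^{5/2};\mathcal A\big]\le C,\qquad\mathbb E\big[h(A_1)^{3/2};\mathcal A\big]\le C.$$

*Proof.* Let $B_j$ be $A_2$ with its $j$th row $R_j$ removed. Let $\mathcal A'$ be the event that:

- $A_2$ has independent rows and satisfies (2) and (8);
- every $B_j$ is smooth;
- $R_j$ is tame for $B_j$ whenever $B_j$ is regular.

For $\mathcal A$, require in addition that $A_1$ satisfies (2) and that its last row is tame for $A_2$. The probability assertion follows from Lemma 3.1, Propositions 4.5 and 4.9, and (16).

On $\mathcal A'$, we have $\|\sigma A_2^+e_j\|=1/\rho$, with $\rho$ computed for $B_j$ and $R_j$. If $B_j$ is regular, (16) with $r=3$ bounds the conditional moment of order $5/2$ by $C\ell(B_j)^{5/2}$.

If $B_j$ is not regular, its kernel contains a vector $x$ that is not gradual. For this vector, $\Delta=\|A_2x\|/\sqrt d$ in (8). Hence $\|x\|\le\Lambda(1)|\langle R_j,x\rangle|$, and $1/\rho\le\sigma\Lambda(1)\le C$. Corollary 4.12 now gives the first moment bound, even on $\mathcal A'$. In particular, $\mathbb E[h(A_2)^2;\mathcal A']\le C$.

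Next, $h(A_1)\le h(A_2)+\sum_iN_i/\rho$, with $N_i$ and $\rho$ computed for $A_2$. Condition on each $S_i$ in turn, and use (16) with $r=2$ and then (17). This gives
$$\mathbb E\big[h(A_1)^{3/2};\mathcal A\big]\le C\,\mathbb E\big[\ell(A_2)^{3/2}(1+h(A_2))^{3/2};\mathcal A'\big].$$
The right side is bounded by Hölder's inequality and Corollary 4.12. ∎

### 4.5 The limit law

*Proof of Proposition 4.1.* The first assertion is part of Corollary 4.10. For the second, all statements in probability refer to the event $\mathcal I$. By Corollary 4.10, Lemma 4.6(a) and Lemma 4.14, we may replace this event by $\mathcal A$ or by $\{A_r\text{ is regular}\}$ at a cost of $o(1)$. We use the latter when exposing further rows.

Call a random family of at most $n$ vectors $x_j$ *uniformly square integrable* if
$$\frac1n\sum_j\|x_j\|^2\,1\{\|x_j\|>T\}\to0\quad\text{in probability whenever }T=T(n)\to\infty.$$
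The columns of $\sigma A_2^+$ have this property by Lemma 4.14. We show that it passes from $A_r$ to $A_{r-1}$ for $r=2,1$.

By (18), the new squared norms are $\|x_j\|^2(1+\zeta_j^2/\rho^2)$ and $1/\rho^2$, where $\zeta_j=\langle x_j,\xi\rangle/(\sigma\|x_j\|)$. The variable $1/\rho$ is bounded in probability by (16) and Corollary 4.12. It is therefore enough to consider the family $(\zeta_jx_j)$.

By (4), $\mathbb E[\zeta_j^2\mid A_r]\le C$ for every $j$. The vector $x_j$ lies in the kernel of $A_r$ with row $j$ removed. By Proposition 4.13 and exchangeability, with probability $1-o(1)$ all but $o(n)$ of these kernels have $\operatorname{loc}=o(1)$. For those indices, Lemma 3.6 shows that the variables $\zeta_j^2$ are uniformly integrable given $A_r$. Hence
$$\mathbb E\Big[\frac1n\sum_j\|\zeta_jx_j\|^2\,1\{\|\zeta_jx_j\|>T\}\ \Big|\ A_r\Big]\le\frac Cn\sum_{j\in H}\|x_j\|^2+o(1)\,h(A_r)^2,$$
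where $H$ consists of the $o(n)$ exceptional indices and those with $\|x_j\|>\sqrt T$. The right side tends to zero in probability. Thus the columns $x_1,\dots,x_n$ of $\sigma Q^{-1}$ are uniformly square integrable.

Following [20], for fixed $k$ we compare
$$M=\frac1n\sum_{j=1}^nx_jx_j^T\qquad\text{and}\qquad M_k=\frac1k\sum_{j>n-k}x_jx_j^T.$$
Given the rows of $Q$ up to order, the second sum is a uniform sample from the first. The parts with $\|x_j\|\le T$ differ by at most $T^2/\sqrt k$ in expected Hilbert–Schmidt norm. The remaining parts have the same conditional expected trace, which is small in probability for large $T$. So $\|M-M_k\|\to0$ in probability as $n\to\infty$ and then $k\to\infty$.

Let the columns of $Y$ be an orthonormal basis of $\ker A_k$, and let $R$ consist of the last $k$ rows of $Q$. Put $\Gamma=RY/\sigma$. The last $k$ columns of $\sigma Q^{-1}$ form the matrix $Y\Gamma^{-1}$. Therefore
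$$\|M\|=\frac{\sigma^2}{ns_n(Q)^2},\qquad\|M_k\|=\frac1{ks_k(\Gamma)^2}.$$
Given $A_k$, the rows of $\Gamma$ are independent. By Proposition 4.13 and Lemma 3.6, $\Gamma$ converges in law to a standard Gaussian $k\times k$ matrix. Letting $k\to\infty$ and using (1) completes the proof. ∎

### 4.6 Comparing small scales

*Proof of Proposition 4.2.* The event $\mathcal E(\varepsilon)$ is invariant under row permutations. By Lemma 4.6(b), the part of it on which $A_2$ is degenerate has probability at most $o(1)\Pr(\mathcal E(\varepsilon))+O(\beta)$. Lemma 4.14 gives
$$\Pr(\mathcal E(\varepsilon))=(1+o(1))\Pr(\mathcal E(\varepsilon)\cap\mathcal A)+o(\varepsilon).$$

Use the notation of Section 4.4 with $A=A_1$ and $h=h(A_1)$. By (18),
$$N/\rho\le\sigma\|Q^{-1}\|/\sqrt n\le N/\rho+h.$$
We have $\Pr(\mathcal A,\ h>\varepsilon^{-3/4})\le C\varepsilon^{9/8}$ and $\Pr(\mathcal A,\ \rho=0)\le C\beta$. Put
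$$g(\varepsilon)=\varepsilon^{-1}\Pr(\mathcal A,\ \rho\le\varepsilon N).$$
It suffices to show that $g(\varepsilon)$ is bounded and that $g(\varepsilon)-g(\varepsilon')\to0$, for all sequences as in the proposition.

*Truncation.* By (17), Corollary 4.12, Lemma 4.14 and Hölder's inequality, $\mathbb E[(\ell N_i)^{6/5};\mathcal A]\le C$. Use $N\le k_0\max_iN_i$, and apply (16) conditionally on each $S_i$. This shows that $g$ is bounded. It also shows that the contribution to $g(\varepsilon)$ of the event $\max(N,\ell,h)>T$ is at most
$$C\sum_i\mathbb E\big[\ell N_i;\ \mathcal A,\ \max(k_0N_i,\ell,h)>T\big]+o(1)\le CT^{-1/6}+o(1).$$

Fix $T$, and consider any deterministic sequence of regular smooth matrices $A_1$ with $\ell,h\le T$. Let $\nu_\varepsilon$ be $\varepsilon^{-1}$ times the law of $(\rho/\varepsilon,N)$ on $[0,\infty)^2$. It remains to prove that, for every continuous compactly supported $\chi$,
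$$\int1\{s\le t\}\chi(t)\,d(\nu_\varepsilon-\nu_{\varepsilon'})(s,t)\to0.\tag{19}$$

*Laplace transforms.* Let $v$ be a unit kernel vector, so that $y=\ell\sqrt n\,v$ is a frame. For fixed $a>0$ and $b\ge0$, put
$$u=\varepsilon\ell\sqrt{q/(2a)},\qquad x=\sqrt{2bp}\,A_1^+G,$$
where $G$ is a standard Gaussian vector. By (10),
$$\int e^{-as^2-bt^2}\,d\nu_\varepsilon=\ell\sqrt{q/(2a)}\;e^{-b/n}\,\mathbb E_Gf_u(y;\emptyset,0,x).\tag{20}$$
Here $\beta\le u\to0$, $|f_u|\le C$ and $\mathbb E\|x\|^2=O(n)$. By (12) and Lemma 4.7, we may replace $f_u$ by $f_{u_1}$ with error $o(1)$. Thus (20) equals $a^{-1/2}H_n(b)+o(1)$, where $H_n(b)$ is bounded and depends on neither $a$ nor $\varepsilon$.

Pass to a subsequence along which $\nu_\varepsilon$ and $\nu_{\varepsilon'}$ converge vaguely. Their transforms converge for $a,b>0$, since the bound at $(a/2,0)$ controls the tails. Both limits have the same transform, of the form $a^{-1/2}H(b)$.

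By uniqueness of Laplace transforms, the two limits coincide and are the product of Lebesgue measure in $s$ with a measure in $t$. The line $s=t$ therefore has limiting measure zero, and (19) follows. This proves Proposition 4.2, and with it Theorem 1.1. ∎

## 5. Proof of Theorem 1.2

We again argue along subsequences, and may assume $\delta<1/2$. If $d-\log n\to-\infty$, then $\lambda\to\infty$. The number of zero columns has mean $\lambda$ and variance at most $\lambda$, so both sides tend to $1$.

Otherwise we may assume that $d\ge\log n-K$ for a fixed $K\ge10$. Apply Section 4 with a small $\delta'$ in place of $\delta$. By Corollary 4.10 and Lemma 4.6(a), the probability that $Q$ is singular without a zero column is $O(E)$, where
$$E=n\beta+\begin{cases}nd^2e^{-1.8d},&d\le\log^2n,\\ n^{k_*}(p^2+q^2)^n,&d>\log^2n.\end{cases}$$
We use the elementary bounds
$$q^n\ge e^{-1.4d},\qquad(p^2+q^2)^n\le q^ne^{-(1-2p)d},\qquad\binom nd\ge\max\Big\{p^{-d},\ \frac{q^{-n}(q/p)^d}{n+1}\Big\}.$$
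For small enough $\delta'$, they give $E=o(\lambda)$ when $p\le1/2-\delta/2$, and $E=O((1/2+\delta)^n)$ otherwise. Since $\lambda\le e^K$, (13) yields
$$\Pr(Q\text{ is singular})=(1+o(1))(1-e^{-\lambda})+O\big((1/2+\delta)^n\big).$$

By Theorem 1.1 and Proposition 4.1, together with monotonicity for $\varepsilon<\beta$,
$$\Pr(\mathcal E(\varepsilon))=(1+o(1))\,e^{-\lambda}\big(1-e^{-\varepsilon-\varepsilon^2/2}\big)+O(\beta)$$
for all $\varepsilon\ge0$. Since $\beta\le E$, adding the last two displays proves the formula. If $d\le(1/2-\delta)n$, then $\lambda\ge n(1/2+\delta)^n$, so the additive error is absorbed in the main term. ∎
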